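\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\MLdeg}{MLdeg}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Bounding handle decompositions using maximum likelihood degrees}
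\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximum likelihood degree of a smooth very affine variety is its signed Euler characteristic. We show that, when it is nonzero, this one number bounds the size of a handle decomposition of the variety. If the dimension is $d$ and the maximum likelihood degree is $m>0$, then there is a plurisubharmonic Morse exhaustion with at most $(5d)^{8d^2}m^2$ critical points. The bound involves neither the degree nor the ambient dimension, and no hypothesis is made at infinity. It gives degree-free bounds for fundamental groups, for homology with arbitrary local coefficients, for real loci, and for arbitrarily singular hypersurfaces in a torus.
\end{abstract}

\maketitle

\section{Introduction}

Upper bounds for the topology of an algebraic variety are usually stated in terms of the degrees of its equations. This is so in Milnor's theorem \cite{Mil} and in recent refinements such as \cite{WZ,PZZ}. For a subvariety of an algebraic torus, algebraic statistics provides a different measure of complexity, the maximum likelihood degree (ML degree) \cite{CHKS}. It can be far smaller than the degree.

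The ML degree has a topological meaning. For a smooth variety it is the signed Euler characteristic \cite{FK,Huh13}, and for a singular one it is the signed Euler characteristic weighted by the Euler obstruction function. Rodriguez and Wang \cite{RW} reversed this relation and computed Euler obstructions from ML degrees. All of these results concern Euler characteristics, which are alternating sums. They leave open how much topology can be hidden by cancellation. Can a smooth model of fixed dimension have few likelihood critical points and still be topologically complicated?

We prove that it cannot, provided the ML degree is not zero. The dimension and the ML degree bound the number of handles needed to build the variety. The closest earlier result we know concerns complements of hyperplane arrangements. There, Swartz's matroid inequalities \cite{Swa} bound the Betti numbers by the beta invariant and the rank, and the minimality theorem \cite{DP,Ran} turns this into a bound on cells. Neither tool is available for nonlinear varieties. Moreover, the varieties with given dimension and ML degree do not form a bounded family (Example \ref{ex:unbounded}).

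\subsection{Likelihood curves and the main result}
Let $T=(\bC^*)^N$ have coordinates $z_1,\dots,z_N$, and let $X\subset T$ be a smooth irreducible closed subvariety of dimension $d\ge1$. For $u\in\bC^N$ put $\eta_u=\sum u_i\,dz_i/z_i$, and let
\[
\Lambda=\{(x,u)\in X\times\bC^N:\ \eta_u|_{T_xX}=0\}.
\]
This is a vector bundle of rank $N-d$ over $X$. The degree of the projection $q:\Lambda\to\bC^N$ is the \textbf{ML degree}
\[
m=\MLdeg(X)=(-1)^d\chi(X).
\]
We assume $m>0$. Our main result is the following.

\begin{theorem}\label{mainthm}
Let $X\subset T$ be a smooth irreducible closed subvariety of dimension $d\geq 1$ and ML degree $m>0$. There are at most $2d$ Laurent monomials $f_i$, and real numbers $c_i$, such that
\[
\varphi=\tfrac12\sum_i(\log|f_i|-c_i)^2
\]
is a proper, strictly plurisubharmonic Morse function on $X$ with at most
\[
(5d)^{8d^2}\,m^2
\]
critical points. In particular, $X$ is diffeomorphic to the interior of a handlebody with at most this many handles, all of index at most $d$.
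\end{theorem}

\begin{remark}
Every handle decomposition of $X$ has at least $|\chi(X)|=m$ handles. So, in fixed dimension, the least number of handles and the ML degree bound each other polynomially. The theorem fails if $m=0$ or if $X$ is singular, and the constant must grow at least exponentially in $d$; see Section \ref{sec:examples}. Our method does not decide whether $m^2$ can be replaced by $m$.
\end{remark}

The proof passes through the following curve.

\begin{definition}
For a general two-dimensional subspace $\Pi\subset\bC^N$, the \textbf{likelihood curve} of $X$ is
\[
C=\{(x,[u])\in X\times\bP(\Pi):\ \eta_u|_{T_xX}=0\}.
\]
\end{definition}

By Bertini's theorem $C$ is smooth. It has degree $m$ over $\bP(\Pi)$, and its Euler characteristic does not depend on the general $\Pi$. Its branch points and punctures record the data discriminant of \cite{RT}.

\begin{prop}\label{prop:curve}
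The likelihood curve satisfies $-\chi(C)\le(3d^2-2)\,m$.
\end{prop}

In Section \ref{sec:models} we compactify the map $X\to(\bC^*)^2$ attached to $\Pi$, using the relative desingularization of Abramovich, Temkin and W{\l}odarczyk \cite{ATW}. In Section \ref{sec:hodge} we prove Proposition \ref{prop:curve} by computing the second moment of the twisted Hodge numbers of $X$. This is a logarithmic form of the Libgober--Wood identity \cite{LW}. It has boundary terms, and the main point is that they have a sign. Second moments are used in a similar spirit in work on spectra of singularities \cite{Her} and on factorial ratios \cite{BB}. In Section \ref{sec:morse} we deduce Theorem \ref{mainthm} by Khovanskii's fewnomial method \cite{Kho}: the coordinates $z_i$ have uncontrolled degree as functions of the data $u$, but their logarithmic derivatives do not.

\section{Logarithmic models of a pencil}\label{sec:models}

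In Sections \ref{sec:models}--\ref{sec:morse} we assume only that $X$ is smooth, that $z:X\to T$ is finite and unramified, and that $m=(-1)^d\chi(X)>0$. The definitions of $\Lambda$ and $C$ are unchanged.

\subsection{Pairs and log smooth maps}
A \emph{pair} $(Y,D)$ is a smooth variety with a simple normal crossing divisor. Suppose that $Y$ is projective and $Y\setminus D=X$. To each component $D_i$ of $D$ we attach the vector
\[
b_i=(\ord_{D_i}z_1,\dots,\ord_{D_i}z_N)\in\bZ^N .
\]
By the valuative criterion, properness of $z$ is equivalent to the following condition:
\begin{equation}\label{eq:proper}
\sum_{i\in I}n_ib_i\ne0\quad\text{whenever } I\neq\emptyset,\quad\bigcap_{i\in I}D_i\ne\emptyset,\quad\text{and all }n_i>0.
\end{equation}
The residue of $\eta_u$ along $D_i$ is $u\cdot b_i$. Hence a general $\eta_u$ has no zeros on $D$ as a section of $\Omega^1_Y(\log D)$, and $\deg q=c_d(\Omega^1_Y(\log D))=m$, as in \cite{Huh13}.

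A morphism of pairs $\pi:(Y,D)\to(S,B)$ is \emph{log smooth} at $y$ if $\pi^*\Omega^1_S(\log B)\to\Omega^1_Y(\log D)$ is injective on the fiber at $y$. Toroidal varieties will appear in intermediate steps, and we use two standard facts about them \cite{Kato,Niz}. Log smoothness is preserved by saturated base change. Also, a toroidal variety can be turned into a pair by a toroidal blowup; this pulls back $\Omega^1(\log)$ and changes nothing where the variety and its boundary are smooth.

We need the following case of relative desingularization.

\begin{theorem}\cite[Theorems 1.2.12 and 1.2.14]{ATW}\label{thm:ATW}
Let $(Z,D)\to(S,B)$ be a morphism of pairs which is log smooth over $S\setminus B$. There is a blowup $S'\to S$, trivial over $S\setminus B$, with the following property. For every pair $S''$ which dominates $S'$ and is obtained from $S$ by blowing up in the boundary, the saturated base change $Z''\to S''$ becomes log smooth after a blowup of $Z''$ whose center is disjoint from the locus where $Z''\to S''$ is already log smooth.
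\end{theorem}

\subsection{Construction of the model}
Assume $d\ge2$. Rational planes are Zariski dense in the Grassmannian, so we may take the general plane $\Pi$ to be rational. A basis of $\Pi\cap\bZ^N$ gives a monomial map
\[
\pi:X\to(\bC^*)^2 .
\]
For each $x$, the condition $\Pi\subset\Lambda_x$ has codimension $2d>d$. Thus $d\pi$ has rank at least one everywhere, and $C$ is identified with the subscheme of $X$ on which $d\pi$ has rank one.

For $n\ge1$ we may pull $X$ back along the $n$-th power map of $(\bC^*)^2$. This multiplies both $m$ and $\chi(C)$ by $n^2$, so it does not affect Proposition \ref{prop:curve}. The new $X$ may be disconnected, which is harmless in this section and the next.

\begin{prop}\label{prop:model}
After such a pullback, $\pi$ extends to a morphism of projective pairs $\pi:(Y,D)\to(S,B)$, with $Y\setminus D=X$ and $S\setminus B=(\bC^*)^2$, such that the following hold.
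\begin{enumerate}
\item $S$ is obtained from a smooth toric surface by successively blowing up boundary points.
\item $\pi$ is log smooth outside the closure $\bar C$ of $C$.
\item Near each point of $\bar C\cap D$ there are analytic coordinates in which $D=\{t=0\}$, $B=\{t=0\}$ and
\[
\pi(t,w_1,\dots,w_{d-1})=(t,\ w_1^2+\dots+w_{d-1}^2).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We call the points of $\bar C\cap D$ the \emph{ends}.

\emph{Step 1: the part over the torus.} Start with any projective pair $(Y,D)$ compactifying $X$. Suppose that $\eta_u$ vanishes at $y\in D$ for some nonzero $u\in\Pi$. Then $u\cdot b_i=0$ for all $D_i\ni y$. Since $\Pi$ is general, restriction to $\Pi$ keeps every $b_i$ nonzero and keeps independent pairs $b_i,b_j$ independent. So the vectors $b_i$ with $D_i\ni y$ are proportional, with positive ratios by \eqref{eq:proper}.

Choose a smooth projective toric surface $S$ whose fan contains all the rays $\bR_{\geq0}\,b_i|_\Pi$. After a toroidal blowup of $Y$, the map $\pi$ extends to $Y\to S$. The points lying over those just considered are mapped to smooth points of $B$. Therefore, over $(\bC^*)^2$, the curve $C$ is closed and $\pi$ is log smooth outside $C$. All later operations preserve this property.

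\emph{Step 2: normal form at the ends.} Blow up points of $Y$ until $\bar C$ is smooth and meets $D$ transversally at smooth points of $D$. At an end $p$, choose a basis $t,g$ of characters of $(\bC^*)^2$ such that $t$ is a local equation of $B$ and $g$ is a unit. There are coordinates $(\tau,w)$ at $p$ with $t=\tau^e$ and $\bar C=\{w=0\}$. The scheme $C$ is defined by $\partial g/\partial w=0$. Hence the Hessian of $g$ in $w$ is nondegenerate along $C$ for small $\tau\neq0$. We diagonalize it over $\bC\{\tau\}$.

Now pull back by an $n$ that is divisible by all the numbers $2e$, normalize, and resolve toroidally. At each new end we obtain coordinates $(t,w)$ on $Y$ and $(t,g)$ on $S$ with
\[
g=g_0(t)+\sum_it^{2a_i}w_i^2+O(|w|^3).
\]
Take $K$ larger than all the numbers $3a_i$, and so large that distinct germs $\{g=g_0(t)\}$ have contact order less than $2K$. On $S$, blow up the first $2K$ infinitely near points of each germ. On $Y$, make the weighted blowup of each end with weights $(1,K-a_1,\dots,K-a_{d-1})$. In the charts $w_i=t^{K-a_i}w_i'$ and $g=g_0(t)+t^{2K}g'$, we have
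\[
g'=\sum_i w_i'^2+t\cdot O(|w'|^3).
\]
The Morse lemma with a parameter gives (3). Finally, resolve the singularities of $Y$ and $D$, and the indeterminacy of $\pi$, by blowups over $B$ and away from the ends. Now (1) and (3) hold.

\emph{Step 3: log smoothness.} Apply Theorem \ref{thm:ATW} to $Z=Y\setminus\bar C$. We may take $S'\to S$ to be a sequence of blowups of boundary points. It remains to restore (3) after the base change.

Fix an end $p$, with coordinates as in (3) and $g=\sum w_i^2$. Let $S_{p,K}$ be obtained by blowing up the first $2K$ infinitely near points of $\Gamma=\{g=0\}$. Let $S''$ be obtained by blowing up all points used for $S'$ or for one of the $S_{p,K}$. For large $K$, each map $S''\to S_{p,K}$ is an isomorphism near the point where the strict transform of $\Gamma$ meets the boundary.

Blow up the ideal $(t^K,w_1,\dots,w_{d-1})$ at $p$. In the chart $w=t^Kw'$, the map lifts to $S_{p,K}$ and has the form (3). The complement of $\bar C$ is covered by the toroidal charts
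\[
w=\rho\zeta,\qquad t^K=\rho\rho',\qquad g=\rho^2Q(\zeta),
\]
where $\zeta$ lies in an affine chart of $\bP^{d-2}$ and $Q=\sum\zeta_i^2$. The quadric $\{Q=0\}$ is smooth or empty. So on these charts $(t,g)$ is log smooth for the enlarged boundaries $\{tg=0\}$ of source and target. Since $S_{p,K}\to S$ is toric in $(t,g)$, the same is true after saturated base change to $S_{p,K}$.

Away from the strict transform of $\Gamma$, the enlarged boundaries are the original ones. Near it we have $g=t^{2K}g'$, and the base change is given by $Q(\zeta)=\rho'^2g'$. Using $Q$ as one of the $\zeta$-coordinates, we see that this is the product of the toric surface $\{t^K=\rho\rho'\}$ and a smooth space on which $g'$ is a coordinate. Thus the map to $S_{p,K}$ is log smooth outside $\bar C$ for the original boundaries. This property and (3) persist after base change to $S''$.

Do this at all ends, and let $Y''$ be the normalized main part of the base change to $S''$. Then $Y''$ is projective, and it satisfies (2) and (3) over a neighborhood of $\bar C\subset Y$. The center of the blowup in Theorem \ref{thm:ATW} lies over the complement of this neighborhood. Pull its ideal back to $Y''$, extend it by the unit ideal, blow it up and normalize. A final toroidal resolution gives the required $Y$.
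\end{proof}

\subsection{Chern classes of the model}
Fix a model as in Proposition \ref{prop:model}. We omit $\pi^*$ from classes pulled back from $S$, and we write $C$ for the class of $\bar C$ in intersection numbers.

Call a blowup in (1) \emph{free} if its center is a smooth point of the boundary. For each free blowup $v$, let $F_v$ be the total transform in $S$ of its exceptional curve. Then
\begin{equation}\label{eq:kappa}
\kappa:=K_S+B=\sum_vF_v,\qquad F_v^2=-1,\qquad F_v\cdot F_{v'}=0\quad(v\ne v').
\end{equation}
Also $c_2(\Omega^1_S(\log B))=\chi((\bC^*)^2)=0$. Let $r=1+r_1+r_2+\cdots$ be the total Chern class of $\Omega^1_Y(\log D)-\pi^*\Omega^1_S(\log B)$, with $r_0=1$ and $r_{-1}=0$. The degeneracy scheme of the logarithmic differential of $\pi$ is the smooth curve $\bar C$. By the Whitney and Porteous formulas,
\begin{equation}\label{eq:chern}
c(\Omega^1_Y(\log D))=(1+\kappa)\,r,\qquad r_{d-1}=[\bar C].
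\end{equation}

\begin{lemma}\label{lem:adjunction}
We have $-\chi(C)=2r_1C-(d-3)\kappa C+(d-2)m$.
\end{lemma}

\begin{proof}
Along $\bar C$ the map $\pi^*\Omega^1_S(\log B)\to\Omega^1_Y(\log D)$ has rank one. Let $\mathcal K$, $\mathcal I$ and $\mathcal Q$ be its kernel, image and cokernel. The forms $\eta_u$ with $u\in\Pi$ generate $\mathcal I$; at an end, one of them has nonzero residue. They define the map $\bar C\to\bP(\Pi)$, so $\deg\mathcal I=m$. Hence $\deg\mathcal K=\kappa C-m$ and $\deg\mathcal Q=(r_1+\kappa)C-m$. The normal bundle of $\bar C$ is $\mathcal K^{-1}\otimes\mathcal Q$, and adjunction gives
\[
-\chi(C)=(K_Y+D)C+\deg\mathcal Q-(d-1)\deg\mathcal K .
\]
Substituting $K_Y+D=r_1+\kappa$ gives the formula.
\end{proof}

\section{Hodge-theoretic aspect of maximum likelihood degree}\label{sec:hodge}

In this section we prove Proposition \ref{prop:curve}.

\subsection{Moments of twisted Hodge numbers}
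Let $(Y,E)$ be a projective pair of dimension $d$ with $Y\setminus E$ affine. Call $\Delta=\sum\Delta_iE_i$ \emph{admissible} if it is a real linear combination of divisors of units on $Y\setminus E$, and no coefficient $\Delta_i$ is an integer.

\begin{theorem}\cite[Sections 3 and 6]{EV}\label{thm:EV}
If $\Delta$ is admissible, then $H^j(Y,\Omega^p_Y(\log E)\otimes\cO(\lfloor\Delta\rfloor))=0$ for $p+j\ne d$.
\end{theorem}

Indeed, $\Delta$ can be taken rational without changing $\lfloor\Delta\rfloor$. Then $\cO(\lfloor\Delta\rfloor)$ has a logarithmic connection with finite monodromy and residues $\{\Delta_i\}\in(0,1)$. Its Hodge--de Rham spectral sequence degenerates. The abutment is both the cohomology and the compactly supported cohomology of a local system on the affine variety $Y\setminus E$, so it is concentrated in degree $d$.

Put
\[
h^p(\Delta)=h^{d-p}\big(Y,\Omega^p_Y(\log E)\otimes\cO(\lfloor\Delta\rfloor)\big),\qquad
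\cH(\Delta;t)=\sum_ph^p(\Delta)\,e^{(p-d/2)t}.
\]
Let $x_1,\dots,x_d$ be the Chern roots and $c_j$ the Chern classes of $\Omega^1_Y(\log E)$. Set
\[
\sigma(x)=\frac{e^{x/2}-e^{-x/2}}{x}=1+\frac{x^2}{24}+\cdots,\qquad
\beta=\sum_i\Big(\frac12-\{\Delta_i\}\Big)E_i .
\]
The residue sequence shows that the Todd class of $Y$ is $\prod_j\frac{x_j}{e^{x_j}-1}\prod_i\frac{E_i}{1-e^{-E_i}}$. The class of $\Delta$ is zero. So Theorem \ref{thm:EV} and Riemann--Roch give
\begin{equation}\label{eq:RR}
\cH(\Delta;t)=\int_Y\ \prod_j(t+x_j)\cdot\prod_j\frac{\sigma(t+x_j)}{\sigma(x_j)}\cdot\frac{e^{\beta}}{\prod_i\sigma(E_i)} .
\end{equation}
Give $t$ degree one. The product of the last two factors is
\begin{equation}\label{eq:expansion}
1+\beta+\frac1{24}\Big(d\,t^2+2tc_1+12\beta^2-\sum_iE_i^2\Big)+\cdots,
\end{equation}
and its part of degree $l$ contributes the coefficient of $t^l$ in \eqref{eq:RR}. Therefore
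\begin{equation}\label{eq:moments}
\begin{gathered}
\cH(\Delta;0)=c_d,\qquad \cH'(\Delta;0)=c_{d-1}\beta,\\
12\,\cH''(\Delta;0)=d\,c_d+2c_1c_{d-1}+c_{d-2}\Big(12\beta^2-\sum_iE_i^2\Big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:monotone}
Let $\Delta,\Delta'$ be admissible with $\lfloor\Delta\rfloor\le\lfloor\Delta'\rfloor$. Suppose that some $\omega\in H^0(Y,\Omega^1_Y(\log E))$ has no zeros on the support of $\lfloor\Delta'\rfloor-\lfloor\Delta\rfloor$. Then there are integers $j_p\geq0$ with
\[
\cH(\Delta';t)-\cH(\Delta;t)=t\,\sigma(t)\sum_{p=1}^d j_p\,e^{(p-(d+1)/2)t}.
\]
\end{lemma}

\begin{proof}
Consider the inclusion
\[
\Omega^\bullet_Y(\log E)\otimes\cO(\lfloor\Delta\rfloor)\subset\Omega^\bullet_Y(\log E)\otimes\cO(\lfloor\Delta'\rfloor)
\]
of complexes with differential $\omega\wedge$. It is a quasi-isomorphism, because both complexes are exact wherever they differ. The induced isomorphism on hypercohomology in degree $d$ maps each step of the filtration by form degree into the corresponding step. By Theorem \ref{thm:EV}, the graded pieces have dimensions $h^p(\Delta)$ and $h^p(\Delta')$. Hence the numbers $j_p=\sum_{i\ge p}(h^i(\Delta')-h^i(\Delta))$ are nonnegative, and $j_0=0$. The formula follows by summation by parts.
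\end{proof}

\subsection{The sign of the boundary terms}
We return to the model of Proposition \ref{prop:model}. For $s\in\bR^N$, put
\[
\Delta(s)=\sum_js_j\dv z_j=\sum_i(b_i\cdot s)D_i .
\]
Fix a free blowup $v$, write $A=\pi^*F_v=\sum a_iD_i$, and set
\[
\beta(\alpha,s)=\sum_i\Big(\frac12-\{b_i\cdot s+\alpha a_i\}\Big)D_i .
\]
Below, $s$ is integrated over $[0,1]^N$ and $\alpha$ over $[0,1]$. Since $b_i\neq0$, each coefficient of $\beta(\alpha,s)$ has mean $0$ and mean square $1/12$ in $s$. Define classes in $H^4(Y,\bR)$ by
\[
\delta=12\int\beta(0,s)^2\,ds-\sum_iD_i^2,\qquad
\delta_v=12\iint\beta(\alpha,s)^2\,ds\,d\alpha-\sum_iD_i^2 .
\]

Choose a very ample linear system on the intermediate surface that contains the center of $v$. A general member pulls back to a divisor $G'$ on $Y$. A general member through the center pulls back to $A+G$. Both $G$ and $G'$ are general members of base point free systems. So $E=D+G+G'$ has simple normal crossings, and its complement is affine. There is a rational function $f$ with $\dv f=A+G-G'$.

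Write $c^v_j=c_j(\Omega^1_Y(\log E))$. The total Chern class is $c^v=(1+\kappa)(1-G)^{-1}(1-G')^{-1}r$. We have $A\kappa=A^2=-AG$ and $AG'=0$, and a product of three divisor classes from $S$ vanishes. Therefore
\begin{equation}\label{eq:onA}
A\cdot c^v=A\cdot r .
\end{equation}

\begin{prop}\label{prop:sign}
For every free blowup $v$,
\[
(d-1)AC+2Ar_1r_{d-2}+2A^2r_{d-2}+Ar_{d-3}\,\delta+c^v_{d-2}(\delta-\delta_v)\ \ge\ 0 .
\]
\end{prop}

\begin{proof}
For $0<\alpha<1$ and almost all $s$, the divisor $\Delta(s)+\alpha\dv f$ is admissible on $(Y,E)$. Its class $\beta$ in \eqref{eq:RR} is
\begin{equation}\label{eq:beta}
\beta(\alpha,s)+(\tfrac12-\alpha)G+(\alpha-\tfrac12)G'=\beta(\alpha,s)+(\alpha-\tfrac12)A .
\end{equation}
Let $\cH_\alpha(t)=\int\cH(\Delta(s)+\alpha\dv f;t)\,ds$, and define $\cH_0$ and $\cH_1$ as one-sided limits.

As $\alpha$ increases in $(0,1)$, the divisor $\lfloor\Delta(s)+\alpha\dv f\rfloor$ increases, and it changes only along the support of $A$. The form $df/f$ has no zeros there, since its residues $a_i$ are positive. Apply Lemma \ref{lem:monotone} at each jump and integrate over $s$. We obtain a finite nonnegative measure $\nu$ on $(0,1)\times(\bZ+\frac{d+1}2)$, with coordinates $(x,y)$, such that
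\begin{equation}\label{eq:nu}
\cH_\alpha(t)-\cH_0(t)=t\,\sigma(t)\int_{x<\alpha}e^{yt}\,d\nu .
\end{equation}
We extract three facts from this identity.

First, by \eqref{eq:moments}, \eqref{eq:beta}, \eqref{eq:onA} and \eqref{eq:chern}, we have $\cH_\alpha'(0)=(\alpha-\frac12)AC$. So the $x$-marginal of $\nu$ is $AC$ times Lebesgue measure.

Second, take $\alpha=1$. We have $\beta(1,s)=\beta(0,s)$ and $e^{A/2}-e^{-A/2}=A$. Thus $\cH_1-\cH_0$ is the mean over $s$ of the integral \eqref{eq:RR} with $e^\beta$ replaced by $Ae^{\beta(0,s)}$. The factors $\sigma(G)$ and $\sigma(G')$ can be dropped, and \eqref{eq:onA} gives
\[
A\prod_j(t+x_j)=t\sum_{i\ge0}t^iAr_{d-1-i}.
\]
Dividing by $t\sigma(t)$ and using \eqref{eq:expansion}, we find
\begin{equation}\label{eq:yy}
12\int y^2\,d\nu=(d-1)AC+2Ar_1r_{d-2}+Ar_{d-3}\,\delta .
\end{equation}

Third, put $\mu(\alpha)=\cH_\alpha''(0)$. By \eqref{eq:nu}, $\mu(\alpha)-\mu(0)=2\int_{x<\alpha}y\,d\nu$. Hence
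\[
\frac{\mu(0)+\mu(1)}2-\int_0^1\mu(\alpha)\,d\alpha=2\int y\,(x-\tfrac12)\,d\nu .
\]
By \eqref{eq:moments} and \eqref{eq:beta}, $\mu(\alpha)$ is a constant plus $c^v_{d-2}\big(\int\beta(\alpha,s)^2ds+(\alpha-\frac12)^2A^2\big)$. Therefore
\begin{equation}\label{eq:xy}
24\int y\,(x-\tfrac12)\,d\nu=c^v_{d-2}(\delta-\delta_v)+2A^2r_{d-2}.
\end{equation}

Now $|y+x-\frac12|$ is at least the distance from $x-\frac12$ to $\bZ+\frac{d+1}2$. The square of this distance has mean $1/12$ for uniformly distributed $x$. By the first fact,
\[
\int(y+x-\tfrac12)^2\,d\nu\ \ge\ \frac{AC}{12}=\int(x-\tfrac12)^2\,d\nu .
\]
This says that the sum of \eqref{eq:yy} and \eqref{eq:xy} is nonnegative.
\end{proof}

\begin{lemma}\label{lem:corners}
We have $\sum_vc^v_{d-2}(\delta-\delta_v)=r_{d-2}\,\delta$.
\end{lemma}

\begin{proof}
Both $\delta$ and $\delta_v$ are combinations of products $D_iD_j$ with $i\neq j$. The fractional parts of two linearly independent integral linear forms are independent random variables. So only pairs with $b_j=\lambda b_i$ occur. Fix such a pair. Its coefficient in $\delta_v$ equals its coefficient in $\delta$ if $a_j=\lambda a_i$, and is zero otherwise.

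Let $W$ be a connected component of $D_i\cap D_j$. For a divisor $\Xi$ supported on the boundary of one of the surfaces in Proposition \ref{prop:model}(1), put
\[
\ell(\Xi)=\ord_{D_j}\pi^*\Xi-\lambda\ord_{D_i}\pi^*\Xi .
\]
Thus $\ell(F_v)=a_j-\lambda a_i$. It suffices to prove that
\begin{equation}\label{eq:W}
\sum_{v:\ \ell(F_v)\ne0}c^v_{d-2}\cdot W=r_{d-2}\cdot W .
\end{equation}

The number $\ell(\Xi)$ can be computed from a local equation of $\Xi$ at the image of any point of $W$. It is zero if this equation is a character. So $\ell=0$ on the initial toric surface. Blowing up a node of the boundary preserves the condition $\ell=0$, since the new local equations are Laurent monomials in the old ones. A free blowup $v$ preserves it exactly when $\ell(F_v)=0$.

If $\ell\ne0$ on some surface in the sequence, then $W$ maps to a node of its boundary. Indeed, near any other point there is at most one boundary component, and a power of its local equation is a character times a unit. Every later free blowup $v'$ then has its center away from the image of $W$, so $\ell(F_{v'})=0$. There are thus two cases.

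If $\ell\ne0$ on $S$, then exactly one $v$ occurs in \eqref{eq:W}. As $W$ lies in a fiber of $\pi$, the classes $\kappa$, $G$ and $G'$ vanish on $W$. So $c^v|_W=r|_W$, which proves \eqref{eq:W}.

If $\ell=0$ on $S$, then the sum is empty. The surjection
\[
\Res_{D_j}-\lambda\Res_{D_i}:\ \Omega^1_Y(\log D)|_W\longrightarrow\cO_W
\]
kills $\pi^*\Omega^1_S(\log B)$. Since $W$ does not meet $\bar C$, the relative logarithmic cotangent sheaf is a bundle of rank $d-2$ on $W$. It has a trivial quotient line bundle, so $r_{d-2}\cdot W=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
If $d=1$, then $C\cong X$ and equality holds. Let $d\ge2$, and take the model of Proposition \ref{prop:model}. Sum Proposition \ref{prop:sign} over $v$. By \eqref{eq:kappa} and Lemma \ref{lem:corners}, the number
\[
\Theta=2\kappa r_1r_{d-2}+2\kappa^2r_{d-2}+(r_{d-2}+\kappa r_{d-3})\,\delta
\]
satisfies $\Theta\ge-(d-1)\kappa C$.

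Now apply \eqref{eq:moments} to $(Y,D)$ and $\Delta(s)$, and integrate over $s$. By \eqref{eq:chern} and Lemma \ref{lem:adjunction},
\begin{align*}
12\int\sum_p\Big(p-\frac d2\Big)^2h^p(\Delta(s))\,ds
&=dm+2(r_1+\kappa)C+\Theta\\
&\ge dm+2r_1C-(d-3)\kappa C\ =\ 2m-\chi(C).
\end{align*}
The numbers $h^p(\Delta(s))$ are nonnegative with sum $m$, and $0\le p\le d$. So the left side is at most $3d^2m$.
\end{proof}

\section{Morse-theoretic aspect of maximum likelihood degree}\label{sec:morse}

In this section we prove Theorem \ref{mainthm}. The variety $X$ is irreducible again.

We first reduce to $N\le2d$. If $N>2d$, compose $z$ with a general monomial map $T\to(\bC^*)^{2d}$. Its linear part is injective on the span of any $d$ of the vectors $b_i$, so \eqref{eq:proper} persists. The tangent spaces of $X$ sweep out a cone of dimension at most $2d$ in the Lie algebra of $T$, and the kernel of the linear part meets this cone only at $0$. So the composite is finite and unramified. From now on $N\le2d$.

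\subsection{Critical points as real solutions}
Write $\Log=(\log|z_1|,\dots,\log|z_N|)$ and $\varphi_c=\frac12|\Log-c|^2$ for $c\in\bR^N$. This function is proper and strictly plurisubharmonic on $X$. Its differential at $x$ is $\operatorname{Re}\eta_u$, where $u=\Log x-c$. So its critical points correspond to the points
\begin{equation}\label{eq:crit}
(x,u)\in\Lambda\qquad\text{with}\qquad u\in\bR^N,\quad\Log x-u=c .
\end{equation}
Let $U\subset\Lambda$ be the open set on which $q$ is \'etale. It is nonempty because $m>0$. Then $M=U\cap q^{-1}(\bR^N)$ is a real manifold with local coordinates $u_1,\dots,u_N$. Define $\Phi:M\to\bR^N$ by $\Phi=\Log-u$.

\begin{lemma}\label{lem:generic}
There is a regular value $c$ of $\Phi$ such that all solutions of \eqref{eq:crit} lie in $M$. For such a $c$, the function $\varphi_c$ is Morse.
\end{lemma}

\begin{proof}
Let $(x_n,u_n)\in\Lambda\setminus U$ with $u_n$ real, and put $c_n=\Log x_n-u_n$. Suppose that $|c_n|\to\infty$ and $c_n/|c_n|\to\theta$. We claim that $\theta$ lies in a fixed semialgebraic cone of dimension less than $N$.

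Assume first that all $u_n\ne0$. The set $\Lambda\setminus U$ is conic, and its projectivization has dimension at most $N-2$. Resolve its components, and compactify the result to a pair $R$ on which the map to $\bP^{N-1}$ extends. After lifting and passing to a subsequence, our points converge to a point $y\in R$. Suppose that $y$ lies on exactly $k\geq0$ boundary components. Let $V\subset\bR^N$ be the span of the vectors of orders of $z$ along these components. Then $\Log x_n$ stays within bounded distance of $V$.

We may assume that $u_n/|u_n|$ converges to a real vector $\xi$, which represents the image of $y$ in $\bP^{N-1}$. The form $\sum u_i\,dz_i/z_i$ vanishes identically on $R$. Taking residues gives $\xi\perp V$. Hence $|u_n|=O(|c_n|)$ and $\theta\in V+\bR\xi$. The vector $\xi$ is a real point of the cone over the image of the stratum containing $y$, and this cone has complex dimension at most $N-1-k$. There are finitely many strata and $\dim V\le k$, so the claim follows in this case.

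If all $u_n=0$, the same argument on a compactification of $X$ places $\theta$ in the span of at most $d<N$ of the vectors $b_i$. This proves the claim.

Consequently, for all $c$ in some nonempty open truncated cone, every solution of \eqref{eq:crit} lies in $M$. By Sard's theorem this set contains a regular value of $\Phi$. Finally, if $\dot x$ lies in the kernel of the Hessian of $\varphi_c$ at a critical point, then $(\dot x,d\Log(\dot x))$ is tangent to $\Lambda$. It is therefore tangent to $M$, and it is killed by $d\Phi$. So $\dot x=0$.
\end{proof}

\subsection{Counting real solutions}
Let $\bar\Lambda$ be the normalization of $\bP^N\supset\bC^N$ in the function field of $\Lambda$. By Zariski's main theorem, $U$ is an open subset of $\bar\Lambda$. For a prime divisor $P\subset\bar\Lambda\setminus U$, let $e_P$ be its ramification index over $\bP^N$. Let $L_a$ be the space of regular functions on $U$ with a pole of order at most $a\,e_P$ along every such $P$.

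The vector fields $\partial_j=\partial/\partial u_j$ lift to $U$. At a general point of $P$, the covering has the form $(w,w')\mapsto(w^{e_P},w')$. It follows that
\[
\partial_jL_a\subset L_{a+1},\qquad u_j\in L_1,\qquad\psi_{ij}:=\partial_j\log z_i\in L_1 .
\]

By homogeneity, the preimage in $\bar\Lambda$ of a general line is the smooth completion $\bar C$ of a likelihood curve. Its points outside $U$ are the points over infinity, the ramification points of $C$, and the punctures of $C$. The Riemann--Hurwitz formula and Proposition \ref{prop:curve} give
\[
\sum_{p\in C}(e_p-1)+\sum_{p\in\bar C\setminus C}e_p=2m-\chi(C)\le3d^2m .
\]
Since $e_p\le2(e_p-1)$ at a ramification point,
\begin{equation}\label{eq:degree}
\bar C\cdot\sum_Pe_PP\ \le\ m+6d^2m\ \le\ 7d^2m .
\end{equation}

Let $\cA_a$ be the space of real valued functions on $M$ that lie in the complex span of the products $f\bar g$ with $f,g\in L_a$. These spaces increase with $a$, and
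\[
\cA_a\cA_{a'}\subset\cA_{a+a'},\qquad\partial_j\cA_a\subset\cA_{a+1},\qquad\partial_j\Phi_i\in\cA_1 .
\]

\begin{lemma}\label{lem:proper}
The function $\rho=\sum_j|u_j|^2+\sum_{i,j}|\psi_{ij}|^2\in\cA_1$ is proper on $M$.
\end{lemma}

\begin{proof}
We check the valuative criterion for $(u,\psi):U\to\bC^{N+N^2}$. Take a punctured arc in $U$ along which $u$ and $\psi$ are regular. Then $dz_i/z_i=\sum_j\psi_{ij}\,du_j$ is regular, so the $z_i$ are units. Since $X\to T$ is proper, the arc has a limit $p\in\Lambda$. The same identity and the boundedness of $\psi$ show that a tangent vector at $p$ killed by all $du_j$ is killed by all $dz_i$. Such a vector is zero, so $p\in U$.
\end{proof}

\begin{lemma}\label{lem:bezout}
For $a\geq1$, any $N$ functions $Q_1,\dots,Q_N\in\cA_a$ have at most $(14d^2a)^Nm^2$ nondegenerate common zeros on $M$.
\end{lemma}

\begin{proof}
Let $U'$ be the complex conjugate variety of $U$. The fiber product $U\times_{\bC^N}U'$ is \'etale over $\bC^N$ of degree $m^2$. It contains $M$ through $p\mapsto(p,\bar p)$. The functions $Q_i$ extend to regular functions on it, and their nondegenerate zeros remain nondegenerate.

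Consider one component of the fiber product, of degree $k$ over $\bC^N$. Choose a smooth projective compactification on which $[1:u]$ and $[1:Q_1:\dots:Q_N]$ are morphisms to $\bP^N$. Let $H$ and $H'$ be the corresponding nef classes, so that $H^N=k$. The component has degree $k/m$ over each of $U$ and $U'$. Counting poles over a general line with \eqref{eq:degree}, we get
\[
H'\cdot H^{N-1}\le2\cdot\frac km\cdot7d^2m\,a=14d^2a\,k .
\]
The Khovanskii--Teissier inequality \cite[Theorem 1.6.1]{Laz} gives
\[
(H')^N\le\frac{(H'\cdot H^{N-1})^N}{(H^N)^{N-1}}\le(14d^2a)^Nk .
\]
This bounds the number of nondegenerate zeros on the component. The degrees $k$ sum to $m^2$.
\end{proof}

For $0\le j\le N$, let $n(j,a)$ be the supremum of the number of nondegenerate solutions on $M$ of the systems
\begin{equation}\label{eq:system}
\Phi_1=c_1,\ \dots,\ \Phi_j=c_j,\qquad Q_{j+1}=\dots=Q_N=0,
\end{equation}
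where $c_i\in\bR$ and $Q_i\in\cA_a$. The next lemma is Khovanskii's form of Rolle's theorem \cite{Kho}.

\begin{lemma}\label{lem:rolle}
For $j,a\ge1$ we have $n(j,a)\le2\,n(j-1,2Na)$.
\end{lemma}

\begin{proof}
Choose finitely many nondegenerate solutions of \eqref{eq:system}. They persist under small changes of the constant terms. By Sard's theorem, we may thus assume that the $N-1$ equations other than $\Phi_j=c_j$ cut out a smooth curve $\gamma$ transversally. This curve is closed in $M$. The Jacobian determinant $J$ of \eqref{eq:system} lies in $\cA_{N(a+1)}\subset\cA_{2Na}$. On $\gamma$, it is the derivative of $\Phi_j$ along a nowhere vanishing vector field.

Suppose that a component of $\gamma$ contains $l\geq1$ of the chosen solutions. They bound $l$ arcs if the component is a circle, and $l-1$ arcs otherwise. On each arc, $\Phi_j$ is nonconstant and has equal values at the endpoints, so $J$ takes both signs. Hence each arc contains a solution of $J=\varepsilon$ in its interior, where $\varepsilon$ is a small regular value of $J|_\gamma$. There are therefore at most $n(j-1,2Na)$ arcs.

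By Lemma \ref{lem:proper}, each of the noncompact components involved meets $\{\rho=R\}$, where $R$ is a large regular value of $\rho|_\gamma$. So there are at most $n(j-1,a)$ of them. Adding the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Take $c$ as in Lemma \ref{lem:generic}. Then $\varphi_c$ is Morse, and its critical points are the solutions of $\Phi=c$, all of which are nondegenerate. By Lemmas \ref{lem:rolle} and \ref{lem:bezout}, their number is at most
\[
n(N,1)\le2^N\,n\big(0,(2N)^N\big)\le(28d^2)^N(2N)^{N^2}m^2 .
\]
Since $N\le2d$, this is at most $(6d)^{4d}(4d)^{4d^2}m^2\le(5d)^{8d^2}m^2$. A critical point of a strictly plurisubharmonic function has index at most $d$. Morse theory now gives the handle decomposition.
\end{proof}

\section{Applications and examples}\label{sec:examples}

In this section we record some consequences of Theorem \ref{mainthm} and show that its hypotheses are needed. Write $\gamma_d=(5d)^{8d^2}$.

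\subsection{Degree-free bounds}

\begin{cor}\label{cor:smooth}
Let $X\subset T$ be a smooth irreducible closed subvariety of dimension $d\geq1$ and ML degree $m>0$.
\begin{enumerate}
\item $X$ is homotopy equivalent to a CW complex with at most $\gamma_dm^2$ cells. In particular, $\pi_1(X)$ has a presentation with at most $\gamma_dm^2$ generators and relations in total.
\item For every local system $\mathcal L$ of finite rank over any field,
\[
\sum_i\dim H^i(X,\mathcal L)\le\gamma_d\,m^2\cdot\operatorname{rank}\mathcal L .
\]
\item If $X$ is defined over $\bR$, then $\sum_i\dim H_i(X(\bR),\mathbb F_2)\le\gamma_dm^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{mainthm}, and (2) follows by using cellular cochains. Part (3) follows from (2) and the Smith--Thom inequality.
\end{proof}

The next statement allows arbitrary singularities. The Euler characteristic in it can be computed from ML degrees of strata and Euler obstructions, as in \cite[Section 3]{RW}.

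\begin{cor}
Let $Z\subset(\bC^*)^d$ be any hypersurface with $\chi(Z)\ne0$. Then, for every field $\mathbb F$,
\[
\sum_i\dim H^i_c(Z,\mathbb F)\le2^d+\gamma_d\,\chi(Z)^2 .
\]
\end{cor}

\begin{proof}
If $Z=\{f=0\}$, then $(z,f)$ embeds the complement of $Z$ as a smooth closed subvariety of $(\bC^*)^{d+1}$. Its ML degree is $|\chi(Z)|$. Apply Corollary \ref{cor:smooth}(2), Poincar\'e duality, and the long exact sequence of compactly supported cohomology.
\end{proof}

\subsection{Illustrative examples}

\begin{example}
Let $X$ be the product of $d-1$ copies of $\bP^1$ minus three points and one copy of $\bP^1$ minus $m+2$ points. Its ML degree is $m$ and its total Betti number is $3^{d-1}(m+2)$. So any bound on the number of handles grows at least linearly in $m$ and exponentially in $d$. The product $X\times\bC^*$ has ML degree zero and twice this total Betti number. So there is no bound when the ML degree vanishes.
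\end{example}

\begin{example}\label{ex:unbounded}
For $a\ge1$, consider the smooth surface
\[
X_a=\{z_3=z_2-(1+z_1)^a\}\subset(\bC^*)^3 .
\]
It is the complement in $(\bC^*)^2$ of a curve isomorphic to $\bC\setminus\{0,-1\}$, so $\MLdeg(X_a)=1$. The units of $X_a$ are generated by $z_1,z_2,z_3$ and the constants. Hence the normalized volume $a$ of the Newton polytope is an invariant of $X_a$. These surfaces are thus pairwise nonisomorphic, and their degrees are unbounded in every system of monomial coordinates. Theorem \ref{mainthm} gives one bound for all of them.
\end{example}

\begin{example}
For $k\ge4$, let $n_j=(-1)^j\binom{k-1}{j-1}$, so that $\sum_{j=1}^k n_j=\sum_{j=1}^k jn_j=0$. Following the Horn parametrization of \cite{Huh14}, let $X\subset(\bC^*)^2$ be the image of $\bP^1\setminus\{1,\dots,k\}$ under the proper map
\[
z_1=\prod_{j=1}^k(w-j)^{n_j},\qquad z_2=\prod_{j=1}^k(w-j)^{jn_j}.
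\]
We have $dz_2/z_2=w\,dz_1/z_1$. So the map is birational onto $X$, and $\MLdeg(X)=1$. On the other hand, the first Betti number of $X$ is at least $k-1$. Thus Theorem \ref{mainthm} has no analogue for singular varieties in terms of the ML degree alone. The discrepancy is recorded by the Euler obstruction function: the branch at $w=\infty$ has multiplicity $k-2$, so $Eu_X(1,1)\ge k-2$.
\end{example}

\end{document}
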